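\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Integrable Orbit Equivalence of Abelian-by-Cyclic Groups: Boundary Maps and Superrigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A free measure-preserving action of a finitely generated group is $L^1$-superrigid if it is conjugate to every free action, of any finitely generated group, that is orbit equivalent to it with integrable cocycles. Ergodic actions of $\ZZ$ are determined by integrable orbit equivalence among actions of $\ZZ$, by a theorem of Belinskaya, while for $\ZZ^d$ with $d\geq2$ even mixing is not preserved. We show that rigidity returns, in the strongest form, for some one-ended amenable groups. Let $\Gamma$ be a solvable Baumslag--Solitar group $\BS(1,k)$ with $k\geq2$, or a group $\ZZ^n\rtimes_A\ZZ$ with $A$ hyperbolic, such as a lattice in Sol. We prove that every free mixing action of $\Gamma$, and in particular every Bernoulli shift, is $L^1$-superrigid. The proof attaches measurable boundary maps to an integrable orbit equivalence, shows that they multiply Haar measure by a constant, and uses mixing to turn them into isometries.
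\end{abstract}

\section{Introduction}\label{sec:intro}

Orbit equivalence theory asks how much of a measure-preserving group action can be recovered from its partition into orbits. For many non-amenable groups and actions, one recovers essentially both the group and the action~\cite{Furman,MonodShalom,Popa}. For amenable groups one recovers nothing, since all free ergodic actions of infinite amenable groups are orbit equivalent~\cite{OW}. It is therefore natural to require that the orbit equivalence respect word lengths on average.

Two free actions of finitely generated groups with the same orbits are \emph{integrably orbit equivalent} if each generator of either group moves points by an integrable distance in the word metric of the other. The model result is Belinskaya's theorem of 1968: two integrably orbit equivalent ergodic actions of $\ZZ$ are conjugate up to an automorphism of $\ZZ$~\cite{Belinskaya}. The integrability condition is optimal~\cite{CJLT}, and an analogue for flows has recently been proved~\cite{Slutsky}. For $\ZZ^d$ with $d\geq2$ the theorem fails, because every free ergodic action is orbit equivalent to a mixing one with bounded cocycles~\cite{FF}.

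For general amenable groups, integrable orbit equivalence is known to preserve entropy~\cite{AustinEntropy}, volume growth~\cite[Appendix]{AustinGrowth} and the isoperimetric profile~\cite{DKLT}. It does not preserve finite presentability: $\BS(1,k)$ and the lamplighter group $\ZZ/k\ZZ\wr\ZZ$ have integrably orbit equivalent actions~\cite{DKLT}. Virtual conjugacy has been obtained for orbit equivalences that are isometries of Cayley graphs with countably many automorphisms~\cite{Joseph}. The problem of comparing the actions of a fixed amenable group quantitatively is raised in~\cite{DKLT}. Its basic rigidity question is whether Belinskaya's theorem has a counterpart for some amenable group that is not virtually cyclic. We know of no published example of an action of such a group that is determined by its integrable, or even bounded, orbit equivalence class.

In this paper we answer this question positively for the groups $\BS(1,k)$ and $\ZZ^n\rtimes_A\ZZ$, with $A$ hyperbolic. No assumption is made on the second group or on its action.

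\medskip\noindent
\textbf{Our contributions.}
\begin{itemize}
\item We show that every integrable orbit equivalence between two actions of such a group $\Gamma$ induces maps between the two boundaries of $\Gamma$ (Theorem~\ref{thm:boundary}), and that these maps multiply Haar measure by a constant (Theorem~\ref{thm:scaling}). This requires no mixing. It is a measurable counterpart of the description of quasi-isometries by boundary maps in~\cite{FarbMosher,EFW}, which we do not use.
\item Given an integrable orbit equivalence from a mixing action of $\Gamma$ to an action of an arbitrary group, we prove that the resulting boundary maps are isometries of translation-invariant metrics (Theorem~\ref{thm:isometry}). The passage to a self-equivalence of $\Gamma$, and the extraction of a homomorphism from it, follow a method of Furman~\cite{Furman}, developed in~\cite{MonodShalom,BFS}.
\item We deduce that every free mixing action of $\Gamma$ is $L^1$-superrigid (Theorem~\ref{thm:main}). It suffices that the abelian normal subgroup act mildly mixing, a type of hypothesis introduced into orbit equivalence rigidity in~\cite{MonodShalom}.
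\item In particular, for these groups, being mixing and being Bernoulli are invariants of integrable orbit equivalence (Corollary~\ref{cor:bernoulli}), and the $L^1$ full group of a mixing action determines the group and the action (Corollary~\ref{cor:full}).
\end{itemize}

\medskip\noindent
\textbf{Organization of the paper.}
Section~\ref{sec:prelim} fixes the definitions and describes the groups. Section~\ref{sec:boundary} constructs the boundary maps, and Section~\ref{sec:isometry} shows that mixing makes them isometries. Section~\ref{sec:conjugacy} derives superrigidity and its consequences. Section~\ref{sec:conclusions} discusses the hypotheses and lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Integrable orbit equivalence and mild mixing}

Unless stated otherwise, actions preserve a standard probability measure, and identities between measurable maps hold almost everywhere. We write $\ell(\cdot)$ for word length with respect to a fixed finite generating set. Recall that all measurable fundamental domains of a free action of a countable group preserving a $\sigma$-finite measure have the same measure.

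Let finitely generated groups $\Gamma$ and $\Lambda$ act freely on $(X,\mu)$ with the same orbits. The cocycles $\alpha:\Gamma\times X\to\Lambda$ and $\beta:\Lambda\times X\to\Gamma$ are defined by
\[
\alpha(\gamma,x)x=\gamma x,\qquad \beta(\lambda,x)x=\lambda x.
\]
For almost every $x$, the maps $\alpha(\cdot,x)$ and $\beta(\cdot,x)$ are mutually inverse bijections.

\begin{definition}\label{def:oe}
Two free actions are \emph{integrably orbit equivalent} if, after identifying their spaces by a measure-preserving isomorphism, they have the same orbits and all the functions $\ell(\alpha(\gamma,\cdot))$ and $\ell(\beta(\lambda,\cdot))$ are integrable. They are \emph{conjugate} if there are an isomorphism $\theta:\Gamma\to\Lambda$ and a measure-preserving isomorphism $\Psi$ with $\Psi(\gamma x)=\theta(\gamma)\Psi(x)$. A free action is \emph{$L^1$-superrigid} if it is conjugate to every free action of a finitely generated group that is integrably orbit equivalent to it.
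\end{definition}

An action of a countable group $H$ is \emph{mildly mixing} if a function $g\in L^2$ must be constant whenever $g\circ h_j\to g$ in $L^2$ for some sequence of distinct elements $h_j\in H$. Mixing implies mild mixing, and both properties pass to infinite subgroups. A mildly mixing action of an infinite abelian group has no non-constant eigenfunction, since every character of the group tends to $1$ along some sequence of distinct elements. In particular, it is ergodic.

\subsection{The groups}

Throughout the paper, $\Gamma$ is the group of maps $\xi\mapsto A^m\xi+h$, with $m\in\ZZ$ and $h\in H$, of an abelian group $V=V^+\oplus V^-$, in one of the following two cases.
\begin{itemize}
\item[(P)] $V=\RR^n$, $H=\ZZ^n$, and $A\in\GL_n(\ZZ)$ has no eigenvalue of modulus $1$. The spaces $V^+$ and $V^-$ are the unstable and stable subspaces of $A$, and $Q=[0,1)^n$. Here $\Gamma=\ZZ^n\rtimes_A\ZZ$.
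\item[(B)] $V^+=\RR$ and $V^-=\QQ_k=\prod_{p\mid k}\QQ_p$, where $k\geq2$. The group $H=\ZZ[1/k]$ is embedded diagonally, and $A$ is multiplication by $k$. We put $\ZZ_k=\prod_{p\mid k}\ZZ_p$ and $Q=[0,1)\times\ZZ_k$. Here $\Gamma=\BS(1,k)$.
\end{itemize}
In both cases $Q$ is a fundamental domain for $H$ in $V$. We call $V^+$ and $V^-$ the \emph{boundaries} of $\Gamma$, identify the signs $\pm$ with $\pm1$, and write $\xi=\xi^++\xi^-$. The group $\Gamma$ acts on each boundary. We write $\tau_v$ for the translation by $v$, identify $h\in H$ with $\tau_h$, and write $t$ for $A$ as an element of $\Gamma$. The \emph{height} of $\xi\mapsto A^m\xi+h$ is $m$, and $\hgt:\Gamma\to\ZZ$ is a homomorphism.

We choose Haar measures $\vol$ on $V^\pm$ whose product gives $Q$ measure $1$. There is $\omega>0$ such that $A$ multiplies the measure on $V^i$ by $e^{i\omega}$. On real boundaries $|\cdot|$ is a Euclidean norm, on $\QQ_k$ we put $|v|=\inf\{k^{-j}:\ v\in k^j\ZZ_k\}$, and on $V$ we put $|\xi|=|\xi^+|+|\xi^-|$. The letter $C$ denotes constants. We shall use the following elementary facts.
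\begin{itemize}
\item[(F1)] $|A^{\pm1}v|\leq C|v|$ for $v\in V$, and $|A^{-im}v|\leq Ce^{-m/C}|v|$ for $v\in V^i$ and $m\geq0$.
\item[(F2)] $|\hgt\gamma|\leq C\ell(\gamma)$ and $|\gamma(0)|\leq C^{\ell(\gamma)}$. At most $(2+R)^C$ elements $h\in H$ satisfy $|h|\leq R$.
\item[(F3)] For every $j\in\ZZ$, the set $Q\times\{j\}$ is a fundamental domain for the free action $\gamma(\xi,m)=(\gamma\xi,m+\hgt\gamma)$ of $\Gamma$ on $V\times\ZZ$.
\item[(F4)] For each $i$ there are distinct $h_j\in H$ with $h_j^i\to0$, namely $h_j=A^{-ij}h$ with $h\neq0$. The projection of $H$ to $V^i$ is dense. (In case (P), it contains arbitrarily small spanning sets.)
\end{itemize}

\section{Boundary maps of self-equivalences}\label{sec:boundary}

In this section we study integrable orbit equivalences from $\Gamma$ to itself. Neither ergodicity nor mixing is assumed.

\begin{definition}
A \emph{self-equivalence} consists of a free action of $\Gamma$ on a probability space $Z$ and a cocycle $c:\Gamma\times Z\to\Gamma$ such that $c(\cdot,z)$ is a bijection for almost every $z$, and $\ell(c(\gamma,\cdot))$ is integrable for every $\gamma$.
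\end{definition}

The rule $c(\gamma,z)*z=\gamma z$ defines a second measure-preserving action of $\Gamma$ on $Z$, with the same orbits. We fix a self-equivalence for the rest of the section.

\subsection{Vertical paths}

For $\xi\in V$ and $m\in\ZZ$, let $\gamma_m(\xi)$ be the unique element of height $m$ with $\gamma_m(\xi)^{-1}\xi\in Q$. Put
\[
p_m(z,\xi)=c\big(\gamma_m(\xi)^{-1},z\big)^{-1},\qquad b_m(z,\xi)=p_m(z,\xi)(0)\in H.
\]
Thus $(\gamma_m(\xi))_m$ is a vertical path in $\Gamma$, and $(p_m)_m$ is its image under the self-equivalence. Since $\gamma_{m+\hgt\gamma}(\gamma\xi)=\gamma\gamma_m(\xi)$, the cocycle identity gives
\begin{equation}\label{eq:equiv}
p_{m+\hgt\gamma}(\gamma z,\gamma\xi)=c(\gamma,z)\,p_m(z,\xi).
\end{equation}
We also have
\begin{equation}\label{eq:step}
b_{m+1}-b_m=A^{\hgt p_m}\big((p_m^{-1}p_{m+1})(0)\big).
\end{equation}
By (F3), $Z\times Q$ is identified with the quotient of $Z\times V\times\ZZ$ by the diagonal action of $\Gamma$. The shift of the last coordinate induces an invertible measure-preserving map $T$ of $Z\times Q$, with
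\[
T^m(z,\xi)=\big(\gamma_m(\xi)^{-1}z,\ \gamma_m(\xi)^{-1}\xi\big).
\]
By~\eqref{eq:equiv}, for $w\in Z\times Q$ we have $p_0(w)=1$ and $p_{m+1}(w)=p_m(w)p_1(T^mw)$.

\begin{lemma}\label{lem:merge}
Let $v\in V^i$. For almost every $\xi$, there are infinitely many $m$ with $im>0$ and $\gamma_m(\xi+v)=\gamma_m(\xi)$.
\end{lemma}
\begin{proof}
The set where $\gamma_m(\xi+v)\neq\gamma_m(\xi)$ is $H$-periodic. Since $A$ preserves the Haar measure of $V/H$, this set has measure $\vol\{\eta\in Q:\ \eta+A^{-m}v\notin Q\}$ in $V/H$. By (F1), this tends to $0$ as $im\to+\infty$. The claim follows from Fatou's lemma.
\end{proof}

The proof of the next lemma combines Hopf's argument with a count similar to the one used by Bowen in~\cite[Appendix]{AustinGrowth}.

\begin{lemma}\label{lem:drift}
There is a $\Gamma$-invariant function $\kappa:Z\to\RR\setminus\{0\}$ such that, for almost every $(z,\xi)\in Z\times V$, as $m\to\pm\infty$,
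\begin{equation}\label{eq:drift}
\hgt p_m=\kappa(z)m+o(|m|),\qquad \ell(p_m^{-1}p_{m+1})=o(|m|).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Existence.} The map $\gamma_1$ takes finitely many values on $Q$, so $\ell(p_1)$ is integrable on $Z\times Q$. Birkhoff's theorem for $T$ and $T^{-1}$, whose limits agree, gives~\eqref{eq:drift} on $Z\times Q$ with a function $\kappa(z,\xi)$. By~\eqref{eq:equiv}, the same holds on $Z\times V$, and $\kappa(\gamma z,\gamma\xi)=\kappa(z,\xi)$. By Lemma~\ref{lem:merge}, $\kappa(z,\xi+v)=\kappa(z,\xi)$ almost everywhere for each $v\in V^+\cup V^-$. Hence $\kappa$ depends only on $z$.

\emph{$\kappa$ does not vanish.} Suppose that $\kappa(z)=0$, that $c(\cdot,z)$ is injective, and that~\eqref{eq:drift} holds for almost every $\xi$. By~\eqref{eq:step}, (F1) and (F2), we have $|b_m|\leq e^{o(m)}$ as $m\to+\infty$. Hence, for every $\delta>0$, the measure of
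\[
E_m=\{\xi\in Q:\ |\hgt p_m|\leq\delta m,\ |b_m|\leq e^{\delta m}\}
\]
tends to $1$. By (F2), for large $m$ the map $p_m(z,\cdot)$ takes at most $e^{C\delta m}$ values on $E_m$, with $C$ independent of $\delta$. By injectivity, the same is true of $\gamma_m$. A value $\gamma$ of $\gamma_m$ is taken on $Q\cap\gamma Q$. This set lies in the product of the $V^+$-projection of $Q$ and the $V^-$-projection of $\gamma Q$, so its measure is at most $Ce^{-\omega m}$. Thus $\vol(E_m)\leq Ce^{(C\delta-\omega)m}$, a contradiction for small $\delta$.
\end{proof}

\subsection{The boundary map}

Let $\eps(z)$ be the sign of $\kappa(z)$.

\begin{theorem}\label{thm:boundary}
There is a measurable map $F:Z\times V\to V$, unique up to null sets, such that
\begin{equation}\label{eq:F}
F_{\gamma z}(\gamma\xi)=c(\gamma,z)F_z(\xi)\qquad\text{for every }\gamma\in\Gamma.
\end{equation}
It has the form $F_z(\xi)=\psi_z^+(\xi^+)+\psi_z^-(\xi^-)$, with $\psi_z^i:V^i\to V^{i\eps(z)}$.
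\end{theorem}
\begin{proof}
\emph{Existence.} Fix $i$ and let $im\to-\infty$. By~\eqref{eq:drift}, $\hgt p_m$ tends to infinity linearly, with sign $-i\eps$. By~\eqref{eq:step}, (F1) and (F2), the $V^{i\eps}$-component of $b_{m+1}-b_m$ decays exponentially. So the $V^{i\eps}$-component of $b_m(z,\xi)$ converges. By Lemma~\ref{lem:merge}, the limit is invariant under translation of $\xi$ by each $v\in V^{-i}$, so it is a function $\psi^i_z(\xi^i)$. Equation~\eqref{eq:F} follows from~\eqref{eq:equiv}.

\emph{Uniqueness.} Let $U$ be the difference of two solutions of~\eqref{eq:F}. Then $U(T^mw)=A^{-\hgt p_m(w)}U(w)$ for $w\in Z\times Q$. If $U(w)\neq0$, then $|U(T^mw)|\to\infty$ as $m\to+\infty$ or as $m\to-\infty$, because $\kappa\neq0$. By Poincar\'e recurrence, $U=0$ on $Z\times Q$, and hence on $Z\times V$.
\end{proof}

\subsection{Boundary maps scale the measure}

A measurable map $\psi:V^i\to V^j$ is \emph{measure-scaling}, with \emph{factor} $J(\psi)\in(0,\infty)$, if $\vol(\psi^{-1}E)=\vol(E)/J(\psi)$ for every Borel set $E$. Factors multiply under composition, and $\gamma\in\Gamma$ acts on $V^i$ with factor $e^{i\omega\hgt\gamma}$.

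\begin{theorem}\label{thm:scaling}
For almost every $z$, the maps $\psi^+_z$ and $\psi^-_z$ are measure-scaling.
\end{theorem}
\begin{proof}
Since $\kappa$ is invariant, we may assume that it is bounded. Let $M_z=(F_z)_*\vol$. The group $\Gamma$ preserves the measure on $V$, so~\eqref{eq:F} gives $M_{\gamma*z}=\gamma_*M_z$.

\emph{$M_z(Q)$ is integrable.} Let $S=\{(z,\xi):\ F_z(\xi)\in Q\}$. By~\eqref{eq:equiv}, \eqref{eq:F}, (F3) and the bijectivity of $c(\cdot,z)$, for every $j\in\ZZ$ the set
\[
\{(z,\xi,m):\ (z,\xi)\in S,\ \hgt p_m(z,\xi)=j\}
\]
is a fundamental domain for $\Gamma$ in $Z\times V\times\ZZ$. So it has the same measure as $Z\times Q\times\{0\}$, namely $1$. Averaging over $|j|\leq l$, we get
\[
\int_S\frac{\#\{m:\ |\hgt p_m|\leq l\}}{2l+1}=1.
\]
The integrand tends to $1/|\kappa|$ as $l\to\infty$. By Fatou's lemma, $\int_ZM_z(Q)/|\kappa(z)|\,dz\leq1$. In particular, $M_z$ is locally finite.

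\emph{The density at large scale.} Call \emph{box} a bounded open parallelepiped in a real boundary, or a ball in $\QQ_k$. For boxes $I\subseteq V^+$ and $I'\subseteq V^-$, put $B_j=A^jI\times A^{-j}I'$. Both factors expand in every direction. Hence the sets $\{h\in H:\ h+Q\subseteq B_j\}$ and $\{h\in H:\ (h+Q)\cap B_j\neq\emptyset\}$ are F\o lner sequences of cardinality $(1+o(1))\vol(B_j)$. Since $M_z(h+Q)=M_{(-h)*z}(Q)$, the mean ergodic theorem gives
\[
M_z(B_j)/\vol(B_j)\longrightarrow\sigma(z)\qquad\text{in }L^1(Z),
\]
where $\sigma$ is the conditional expectation of $M_z(Q)$ with respect to the sets invariant under the $*$-action of $H$. The limit does not depend on the boxes. Using the boxes $AI$ and $AI'$ and the identity $M_{t*z}(AB_j)=M_z(B_j)$, we obtain $\sigma(t*z)=\sigma(z)$. Moreover $\sigma>0$, since $M_z$ would vanish on the set $\{\sigma=0\}$.

\emph{Conclusion.} We have $M_z(I\times A^{-2j}I')=M_{t^j*z}(B_j)$, and $\sigma$ is invariant. Therefore
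\[
\frac{M_z(I\times A^{-2j}I')}{\vol(I)\vol(A^{-2j}I')}\longrightarrow\sigma(z)\qquad\text{in }L^1(Z).
\]
By Theorem~\ref{thm:boundary}, $M_z$ is the product of measures $\nu^+_z$ on $V^+$ and $\nu^-_z$ on $V^-$, where $\nu_z^{i\eps}=(\psi^i_z)_*\vol$. Both are non-zero, and hence locally finite. The last quotient is $\nu^+_z(I)/\vol(I)$ times a quantity that does not depend on $I$. Passing to almost everywhere convergent subsequences, we see that $\nu^+_z(I)/\vol(I)$ has the same positive value for all $I$ in any given countable family of boxes. So $\nu^+_z$ is a positive multiple of $\vol$. The sets $A^{2j}I\times I'$ give the same conclusion for $\nu^-_z$.
\end{proof}

\section{Mild mixing makes boundary maps isometric}\label{sec:isometry}

From now on, $\Gamma$ and a finitely generated group $\Lambda$ act freely on $(X,\mu)$ with the same orbits and with integrable cocycles $\alpha$ and $\beta$. We assume that the action of $H$ is mildly mixing.

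\subsection{Composition of boundary maps}

On $Z=X\times X$ define
\[
\gamma(x,y)=(\gamma x,\alpha(\gamma,x)y),\qquad c(\gamma,(x,y))=\beta(\alpha(\gamma,x),y).
\]
This is a self-equivalence. Indeed, $c(\cdot,(x,y))$ is a composition of two bijections, and integrability follows from the bound $\int\ell(\beta(\lambda,y))\,d\mu(y)\leq C\ell(\lambda)$, a consequence of the cocycle identity. Let $F_{x,y}$, $\psi^i_{x,y}$ and $\eps(x,y)$ be the associated objects, and let $J^i_{x,y}=J(\psi^i_{x,y})$. Writing $\lambda=\alpha(\gamma,x)$, equation~\eqref{eq:F} becomes
\begin{equation}\label{eq:lambda}
F_{\lambda x,\lambda y}\circ\beta(\lambda,x)=\beta(\lambda,y)\circ F_{x,y}.
\end{equation}

\begin{lemma}\label{lem:compose}
For almost all $x,y,u\in X$ we have $F_{y,u}\circ F_{x,y}=F_{x,u}$ and $F_{y,x}\circ F_{x,y}=\mathrm{id}$. In particular, $\psi^i_{x,y}$ is injective on a conull set, and
\[
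\psi^i_{x,u}=\psi^{i\eps(x,y)}_{y,u}\circ\psi^i_{x,y}.
\]
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:scaling}, the compositions are well defined almost everywhere. Let $\Gamma$ act on $X^3$ by $\gamma(x,y,u)=(\gamma x,\alpha(\gamma,x)y,\alpha(\gamma,x)u)$. With the cocycle $\beta(\alpha(\gamma,x),u)$, this is a self-equivalence. By~\eqref{eq:lambda}, both $F_{y,u}\circ F_{x,y}$ and $F_{x,u}$ solve~\eqref{eq:F} for it, so they agree by Theorem~\ref{thm:boundary}. The second identity follows in the same way from the cocycle $c(\gamma,z)=\gamma$ on $X^2$. The remaining assertions follow by comparing components, since the maps $\psi^i$ are non-constant.
\end{proof}

\subsection{Averaged distances}

For $r>0$ and $v\in V^i$, write $i\log r/\omega=m+s$ with $m\in\ZZ$ and $0\leq s<1$, and put
\[
|v|_r=(1-s)|A^{-m}v|+s|A^{-m-1}v|.
\]
This is continuous in $r$ and satisfies the triangle inequality in $v$. Moreover,
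\begin{equation}\label{eq:norm}
|Av|_{e^{i\omega}r}=|v|_r,\qquad \vol\{v\in V^i:\ |v|_r<1\}\leq Cr.
\end{equation}
For $x\in X$ and $\xi,\eta\in V^i$, define
\[
d^{i,r}_x(\xi,\eta)=\int_X\min\Big\{1,\ \big|\psi^i_{x,y}(\xi)-\psi^i_{x,y}(\eta)\big|_{rJ^i_{x,y}}\Big\}\,d\mu(y).
\]
This is a pseudometric which depends continuously on $r$. It satisfies, almost everywhere and for all $r$,
\begin{align}
d^{\,i,\,e^{i\omega\hgt\gamma}r}_{\gamma x}(\gamma\xi,\gamma\eta)&=d^{i,r}_x(\xi,\eta),\label{eq:d1}\\
d^{\,i\eps(x,y),\,rJ^i_{x,y}}_y\big(\psi^i_{x,y}(\xi),\psi^i_{x,y}(\eta)\big)&=d^{i,r}_x(\xi,\eta).\label{eq:d2}
\end{align}
To check~\eqref{eq:d1}, replace $y$ by $\alpha(\gamma,x)y$ in the integral on the left, and let $m=\hgt c(\gamma,(x,y))$. By~\eqref{eq:F}, the difference inside the norm is $A^m(\psi^i_{x,y}(\xi)-\psi^i_{x,y}(\eta))$, and the subscript is $e^{i\eps\omega m}rJ^i_{x,y}$. Then apply~\eqref{eq:norm} on $V^{i\eps}$. Equation~\eqref{eq:d2} follows from Lemma~\ref{lem:compose} and the multiplicativity of factors.

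\begin{lemma}\label{lem:metric}
There are functions $D^{i,r}:V^i\to[0,1]$ such that, for almost every $x$ and every $r>0$,
\[
d^{i,r}_x(\xi,\eta)=D^{i,r}(\xi-\eta)\qquad\text{for almost all }(\xi,\eta).
\]
Each $D^{i,r}(\xi-\eta)$ is a complete metric inducing the topology of $V^i$, the set $\{D^{i,r}\leq1/2\}$ is compact, and $D^{i,e^{i\omega}r}(Av)=D^{i,r}(v)$.
\end{lemma}
\begin{proof}
\emph{Independence of $x$.} Let $\phi$ be continuous with compact support on $V^i\times V^i$, and put $g(x)=\iint\phi\,d^{i,r}_x$. By~\eqref{eq:d1}, for $h\in H$,
\[
g(hx)=\iint\phi(\xi+h^i,\eta+h^i)\,d^{i,r}_x(\xi,\eta)\,d\xi\,d\eta.
\]
For the sequence $h_j$ of (F4), it follows that $g\circ h_j\to g$ in $L^\infty$. By mild mixing, $g$ is constant. Using countably many $\phi$, rational $r$ and continuity in $r$, we find a conull set of $x$ on which the almost everywhere class of $d^{i,r}_x$ is independent of $x$, for every $r$. By~\eqref{eq:d1} and (F4), this class is invariant under a dense group of diagonal translations, and hence under all of them. So it has the form $D(\xi-\eta)$.

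\emph{Continuity.} Fix a typical $x$, write $d=d^{i,r}_x$, and let $B\subseteq V^i$ be compact of positive measure. For almost every $v$,
\begin{equation}\label{eq:D}
D(v)=\frac1{\vol(B)}\int_Bd(\eta+v,\eta)\,d\eta.
\end{equation}
Translates of a measurable map converge to it locally in measure. Applying this to each $\psi^i_{x,y}$, dominated convergence gives $\int_Bd(\eta+v,\eta+v')\,d\eta\to0$ as $v'\to v$. By the triangle inequality, the right side of~\eqref{eq:D} is continuous, and we take it as the definition of $D$. Then $D(0)=0$. The function $D$ is even and subadditive almost everywhere, hence everywhere, and so it is uniformly continuous. If $D(v)=0$, then $\psi^i_{x,y}(\eta+v)=\psi^i_{x,y}(\eta)$ for almost every $y$ and almost every $\eta\in B$. This forces $v=0$ by Lemma~\ref{lem:compose}.

\emph{Behavior at infinity.} By Theorem~\ref{thm:scaling} and~\eqref{eq:norm}, for a typical $\eta$,
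\[
\int_{V^i}(1-D)\leq\int_X\vol\Big\{\xi:\ \big|\psi^i_{x,y}(\xi)-\psi^i_{x,y}(\eta)\big|_{rJ^i_{x,y}}<1\Big\}\,d\mu(y)\leq Cr.
\]
Since $D$ is uniformly continuous, $D(v)\to1$ as $v\to\infty$. So $\{D\leq1/2\}$ is compact, and the metric is complete and induces the topology. The last identity is~\eqref{eq:d1} with $\gamma=t$.
\end{proof}

\subsection{The group of boundary isometries}

Let $\GG$ be the set of maps $g(\xi)=g^+(\xi^+)+g^-(\xi^-)$ of $V$ with the following property. For some sign $\eps(g)$, each $g^i:V^i\to V^{i\eps(g)}$ is a measure-scaling homeomorphism, and
\begin{equation}\label{eq:G}
D^{i\eps(g),\,rJ(g^i)}\big(g^i(\xi)-g^i(\eta)\big)=D^{i,r}(\xi-\eta)\qquad\text{for all }r,\xi,\eta.
\end{equation}
Then $\GG$ is a group, and it contains $\Gamma$ by Lemma~\ref{lem:metric}.

\begin{theorem}\label{thm:isometry}
For almost every $(x,y)$, the map $F_{x,y}$ agrees almost everywhere with an element of $\GG$.
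\end{theorem}
\begin{proof}
Let $\psi=\psi^i_{x,y}$. By~\eqref{eq:d2}, Lemma~\ref{lem:metric} and Theorem~\ref{thm:scaling}, for each $r$ the map $\psi$ satisfies the identity in~\eqref{eq:G} for almost all $(\xi,\eta)$. Take $r=1$, and let $E$ be the conull set of those $\xi$ for which it holds for almost every $\eta$. Given $\xi,\xi'\in E$, choose $\eta_j\to\xi'$ such that the identity holds for all the pairs $(\xi,\eta_j)$ and $(\xi',\eta_j)$. Then $\psi(\eta_j)\to\psi(\xi')$, so the identity holds for $(\xi,\xi')$. Thus $\psi|_E$ extends to an isometric embedding of $V^i$. Its image is closed, by completeness, and conull, by Theorem~\ref{thm:scaling}, so it is onto. The identity for the other values of $r$ now holds everywhere by continuity.
\end{proof}

We use the following theorem of Kivioja and Le Donne~\cite[Theorem~1.2]{KLD}. A surjective isometry between connected nilpotent Lie groups, endowed with left-invariant distances inducing the manifold topologies, is the composition of a group homomorphism and a left translation.

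\begin{lemma}\label{lem:affine}
In case (P), every element of $\GG$ is affine, and the subgroup
\[
\GG_0=\{g\in\GG:\ \eps(g)=1,\ J(g^+)=J(g^-)=1\}
\]
acts by isometries of some Euclidean metric. In case (B), every $g\in\GG$ has $\eps(g)=1$, and $g^+$ is affine.
\end{lemma}
\begin{proof}
In case (P), the first assertion follows from~\eqref{eq:G}, Lemma~\ref{lem:metric} and the theorem just quoted. The linear parts of $\GG_0$ preserve the compact neighborhood $\{D^{+,1}\leq1/2\}\times\{D^{-,1}\leq1/2\}$ of $0$. So they form a bounded group, which preserves an inner product. In case (B), $\RR$ is not homeomorphic to $\QQ_k$, and a measure-scaling homeomorphism of $\RR$ is affine.
\end{proof}

\begin{corollary}\label{cor:rho}
There are a homomorphism $\rho:\Lambda\to\GG$ and a measurable map $f:X\to\GG$ such that
\begin{equation}\label{eq:rho}
f(\gamma x)\,\gamma=\rho(\alpha(\gamma,x))\,f(x)\qquad\text{for every }\gamma\in\Gamma.
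\end{equation}
\end{corollary}
\begin{proof}
Replace each $F_{x,y}$ by its continuous representative, whose values depend measurably on $(x,y)$. For a typical $u$, put $f(x)=F_{x,u}$. By Lemma~\ref{lem:compose}, $F_{x,y}=f(y)^{-1}f(x)$. Then~\eqref{eq:lambda} reads
\[
f(\lambda x)\beta(\lambda,x)f(x)^{-1}=f(\lambda y)\beta(\lambda,y)f(y)^{-1}
\]
for almost all $(x,y)$. So both sides equal a constant $\rho(\lambda)$. The cocycle identity shows that $\rho$ is a homomorphism, and~\eqref{eq:rho} follows by taking $\lambda=\alpha(\gamma,x)$.
\end{proof}

\section{From boundary maps to conjugacies}\label{sec:conjugacy}

In this section we show that the affine part of $f$ takes values in a single coset of the image of $\Lambda$, and that this yields a conjugacy.

\subsection{Three auxiliary lemmas}

The first two lemmas are versions of standard arguments from~\cite{Furman}.

\begin{lemma}\label{lem:conj}
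Let $G$ be a group containing $\Gamma$, and let a homomorphism $\rho:\Lambda\to G$ and a map $f:X\to G$ satisfy~\eqref{eq:rho}. Assume that $f(x)=\rho(\varphi(x))g$ for some $g\in G$ and some measurable $\varphi:X\to\Lambda$. Then there is an isomorphism $\theta:\Gamma\to\Lambda$ with $\alpha(\gamma,x)=\varphi(\gamma x)\theta(\gamma)\varphi(x)^{-1}$, and $\Psi(x)=\varphi(x)^{-1}x$ is a conjugacy between the two actions.
\end{lemma}
\begin{proof}
Replacing $\rho$ by $g^{-1}\rho(\cdot)g$ and $f$ by $g^{-1}f$, we may assume that $g=1$. Then
\[
\gamma=\rho\big(\varphi(\gamma x)^{-1}\alpha(\gamma,x)\varphi(x)\big),
\]
so $\Gamma\subseteq\rho(\Lambda)$. Let $\Gamma$ act on $X\times\Lambda$ by $\gamma(x,\lambda)=(\gamma x,\alpha(\gamma,x)\lambda)$. Since $\alpha(\cdot,x)$ is bijective, $X\times\{1\}$ is a fundamental domain. The map $(x,\lambda)\mapsto\rho(\varphi(x)^{-1}\lambda)$ onto $\rho(\Lambda)$ is $\Gamma$-equivariant, and each of its fibers has measure $|\ker\rho|$. The preimage of a transversal of $\Gamma$ in $\rho(\Lambda)$ is another fundamental domain. Hence $|\ker\rho|\cdot[\rho(\Lambda):\Gamma]=1$, and we take $\theta=\rho^{-1}$.

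We now have $\Psi(\gamma x)=\theta(\gamma)\Psi(x)$. If $\Psi(x)=\Psi(x')$, then $x'=\gamma x$ for some $\gamma$, and freeness gives $\theta(\gamma)=1$. So $\Psi$ is injective. Being given piecewise by elements of $\Lambda$, it preserves $\mu$ and has conull image.
\end{proof}

\begin{lemma}\label{lem:finite}
For every finite set $\Sigma\subseteq\Gamma$, only finitely many $\lambda\in\Lambda$ satisfy $\mu\{x:\ \beta(\lambda,x)\in\Sigma\}\geq1/2$.
\end{lemma}
\begin{proof}
Since $\beta(\cdot,x)$ is bijective, the sum of these measures over all $\lambda$ is $|\Sigma|$.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $\Delta$ be a subgroup of $\Aff(\RR^n)$ whose translations form a lattice $\mathcal L$. Let $\ZZ^n$ act on $X$ mildly mixing, and let $f:X\to\Aff(\RR^n)$ be measurable with $f(hx)\tau_h\in\Delta f(x)$ for all $h\in\ZZ^n$. Then $f$ takes values in a single coset $\Delta g$.
\end{lemma}
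\begin{proof}
The linear parts of $\Delta$ preserve $\mathcal L$, so they form a discrete subgroup of $\GL_n(\RR)$. The coset of the linear part of $f(x)$ modulo this subgroup is $\ZZ^n$-invariant, and hence constant. So there are a fixed linear map $L$ and a measurable map $v:X\to\RR^n/\mathcal L$ with $f(x)\in\Delta\tau_{v(x)}L$, and this relation determines $v(x)$. The hypothesis gives $v(hx)=v(x)-Lh$. Composing $v$ with the characters of $\RR^n/\mathcal L$ gives eigenfunctions, which are constant. So $v$ is constant.
\end{proof}

\subsection{The polycyclic groups}

We recall Bieberbach's theorems~\cite[Sections~5.4 and~7.5]{Ratcliffe}. A discrete group of Euclidean isometries preserves an affine subspace on which it acts cocompactly. If it acts cocompactly on the whole space, then its translations form a lattice.

\begin{proposition}\label{prop:P}
In case (P), the map $f$ takes values in a single coset $\rho(\Lambda)g$ of $\Aff(\RR^n)$.
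\end{proposition}
\begin{proof}
Let $\Delta=\rho(\Lambda)$. By Lemma~\ref{lem:torus}, it suffices to prove that the translations in $\Delta$ form a lattice.

\emph{$\Delta$ is discrete.} Choose a compact set $K\subseteq\Aff(\RR^n)$ with $\mu(f^{-1}K)\geq3/4$. If $\rho(\lambda)$ lies in a given compact set $K'$, then $\beta(\lambda,x)=f(\lambda x)^{-1}\rho(\lambda)f(x)$ lies in the finite set $\Gamma\cap K^{-1}K'K$ with probability at least $1/2$. By Lemma~\ref{lem:finite}, there are finitely many such $\lambda$.

\emph{A hyperbolic element.} Let $\Delta_1=\{\delta\in\Delta:\ \eps(\delta)=1\}$ and $\Delta_0=\Delta\cap\GG_0$. The two factors $J$ show that $\Delta_0$ is normal in $\Delta_1$, with abelian quotient. Choose $X_0\subseteq f^{-1}K$ of positive measure on which $\eps(f(x))$ is constant. By~\eqref{eq:rho},
\begin{equation}\label{eq:return}
f(\gamma x)\,\gamma\,f(x)^{-1}\in\Delta_1\qquad\text{whenever }x,\gamma x\in X_0.
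\end{equation}
By Poincar\'e recurrence, this applies to $\gamma=t^m$ for arbitrarily large $m$. For large $m$, the linear part of the resulting element $\delta_0\in\Delta_1$ expands one of $V^\pm$ and contracts the other. In particular, $1$ is not one of its eigenvalues.

\emph{An invariant subspace.} By Lemma~\ref{lem:affine}, $\Delta_0$ is a discrete group of Euclidean isometries. Let $W$ be the direction of an invariant affine subspace on which it acts cocompactly. Every $\Delta_0$-orbit is at finite Hausdorff distance from $W$. Since $\Delta_1$ permutes these orbits, its linear parts preserve $W$, and so $\Delta_1$ acts on $V/W$. The fixed points of $\Delta_0$ in $V/W$ form a non-empty affine subspace, on which $\Delta_1$ acts through an abelian group. The element $\delta_0$ has exactly one fixed point in this subspace, which is therefore fixed by $\Delta_1$. Hence $\Delta_1$ preserves an affine subspace $q+W$.

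\emph{$W=V$.} Suppose not, and let $L(x)$ be the linear part of $f(x)$. Shrinking $X_0$, we find a standard basis vector $h\in\ZZ^n$ and $a>0$ such that $L(x)h$ is at distance at least $a$ from $W$ for all $x\in X_0$. By recurrence, \eqref{eq:return} applies to $\gamma=\tau_{jh}$ for arbitrarily large $j$. The resulting element of $\Delta_1$ sends $q$ to $jL(\gamma x)h+O(1)$, which is outside $q+W$ for large $j$. This is a contradiction.

Thus $\Delta_0$ is cocompact and contains a lattice of translations. Since $\Delta$ is discrete, its translations form a lattice.
\end{proof}

\subsection{The Baumslag--Solitar groups}

In case (B), Lemma~\ref{lem:affine} lets us write $f=(f^+,f^-)$ and $\rho=(\rho^+,\rho^-)$. The group $\Gamma$ embeds in $\Aff(\RR)$ through its action on $V^+$, and $f^+$ and $\rho^+$ satisfy~\eqref{eq:rho} in $\Aff(\RR)$.

\begin{proposition}\label{prop:B}
In case (B), the map $f^+$ takes values in a single coset $\rho^+(\Lambda)g$ of $\Aff(\RR)$.
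\end{proposition}
\begin{proof}
\emph{Reduction to a stabilizer.} The group $\Lambda$ acts through $\rho^-$ on the countable set of compact open subsets of $\QQ_k$. The subgroup $\ZZ\leq H$ preserves $\ZZ_k$. By~\eqref{eq:rho}, the $\Lambda$-orbit of $f^-(x)(\ZZ_k)$ is a $\ZZ$-invariant function of $x$, so it is constant. Choose a set $O$ in this orbit, and a measurable $\varphi_0:X\to\Lambda$ such that $f_0(x)=\rho(\varphi_0(x))^{-1}f(x)$ satisfies $f_0^-(x)(\ZZ_k)=O$. Let $\Lambda_O$ be the stabilizer of $O$, and let $\Delta=\rho^+(\Lambda_O)$. For $h\in\ZZ$, the element $f_0(hx)\tau_hf_0(x)^{-1}$ belongs to $\rho(\Lambda)$ and preserves $O$. Hence
\begin{equation}\label{eq:f0}
f_0^+(hx)\tau_h\in\Delta f_0^+(x)\qquad\text{for }h\in\ZZ.
\end{equation}

\emph{$\Delta$ is discrete.} Choose a compact set $K\subseteq\Aff(\RR)$ and a ball $B\subseteq\QQ_k$ such that $f^+(x)\in K$ and $f^-(x)^{-1}(O)\subseteq B$ with probability at least $3/4$. Let $\lambda\in\Lambda_O$, with $\rho^+(\lambda)$ in a given compact set $K'$. With probability at least $1/2$, the element $\beta(\lambda,x)=f(\lambda x)^{-1}\rho(\lambda)f(x)$ acts on $\RR$ as an element of $K^{-1}K'K$ and sends some point of $B$ into $B$. Elements of $\Gamma$ with these two properties have bounded height, and their translation parts are bounded in both $\RR$ and $\QQ_k$. So they form a finite set, and Lemma~\ref{lem:finite} applies.

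\emph{Conclusion.} Suppose that $\Delta$ contains no non-trivial translation. Then it is abelian and fixes a point $q\in\RR$. By~\eqref{eq:f0}, the function $a(x)=f_0^+(x)^{-1}(q)$ satisfies $a(hx)=a(x)+h$ for $h\in\ZZ$, which contradicts Poincar\'e recurrence. So the translations in $\Delta$ form a lattice in $\RR$. Lemma~\ref{lem:torus}, applied to $f_0^+$ and the mildly mixing action of $\ZZ$, completes the proof.
\end{proof}

\subsection{Superrigidity}

\begin{theorem}\label{thm:main}
Let $\Gamma=\BS(1,k)$ with $k\geq2$, or let $\Gamma=\ZZ^n\rtimes_A\ZZ$ with $A\in\GL_n(\ZZ)$ hyperbolic. Every free action of $\Gamma$ whose restriction to $H$ is mildly mixing, and in particular every free mixing action, is $L^1$-superrigid.

More precisely, if a finitely generated group $\Lambda$ acts freely with the same orbits and with integrable cocycles, then there are an isomorphism $\theta:\Gamma\to\Lambda$ and a measurable map $\varphi:X\to\Lambda$ such that
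\[
\alpha(\gamma,x)=\varphi(\gamma x)\,\theta(\gamma)\,\varphi(x)^{-1},
\]
and $x\mapsto\varphi(x)^{-1}x$ is a conjugacy.
\end{theorem}
\begin{proof}
Let $f$ and $\rho$ be given by Corollary~\ref{cor:rho}. In case (P), apply Proposition~\ref{prop:P} and Lemma~\ref{lem:conj} with $G=\Aff(\RR^n)$. In case (B), apply Proposition~\ref{prop:B} and Lemma~\ref{lem:conj} to $f^+$ and $\rho^+$, with $G=\Aff(\RR)$. In both cases $\varphi$ can be chosen measurably, because $\Lambda$ is countable.
\end{proof}

\begin{corollary}\label{cor:bernoulli}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. If a free action of a finitely generated group $\Lambda$ is integrably orbit equivalent to a free mixing action of $\Gamma$, then $\Lambda\cong\Gamma$ and the action is mixing. If the action of $\Gamma$ is a non-trivial Bernoulli shift, then the action of $\Lambda$ is isomorphic to the Bernoulli shift with the same base.
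\end{corollary}
\begin{proof}
Non-trivial Bernoulli shifts are free and mixing. Both mixing and Bernoulli shifts with a given base are preserved by isomorphisms of the acting group, so Theorem~\ref{thm:main} applies.
\end{proof}

The \emph{$L^1$ full group} of a free action consists of the measure-preserving automorphisms $x\mapsto\gamma(x)x$ with $\int\ell(\gamma(x))\,d\mu(x)<\infty$. Le Ma\^itre proved that two free ergodic actions of finitely generated groups with abstractly isomorphic $L^1$ full groups are integrably orbit equivalent~\cite{LeMaitre}. Together with Theorem~\ref{thm:main}, this gives the following.

\begin{corollary}\label{cor:full}
Let $\Gamma$ act on $X$ as in Theorem~\ref{thm:main}. A free ergodic action of a finitely generated group is conjugate to this action if and only if the two $L^1$ full groups are isomorphic as abstract groups.
\end{corollary}

\section{Conclusions}\label{sec:conclusions}

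We have proved that the free mixing actions of the groups $\BS(1,k)$ and $\ZZ^n\rtimes_A\ZZ$, with $A$ hyperbolic, are determined by their integrable orbit equivalence class, among all free actions of finitely generated groups. Integrability produces measure-scaling boundary maps, and mixing forces them to preserve translation-invariant metrics.

None of the three main hypotheses can be removed. Without integrability the conclusion fails by~\cite{OW}. Without hyperbolicity it fails for $A$ equal to the identity, by~\cite{FF}. Without any mixing assumption it fails for $\BS(1,k)$, because of the orbit equivalence with a lamplighter group constructed in~\cite{DKLT}.

Our method leaves the following questions open.
\begin{itemize}
\item Are mixing actions of lamplighter groups $L^1$-superrigid? Both boundaries are then totally disconnected, so the arguments of Section~\ref{sec:conjugacy} do not apply.
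\item Does Theorem~\ref{thm:main} hold when the cocycles are only in $L^p$ for every $p<1$? For $\ZZ$ the corresponding statement is false~\cite{CJLT}.
\item Which polycyclic groups have $L^1$-superrigid Bernoulli shifts?
\end{itemize}

\end{document}
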